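# The finiteness and amenability problems for automaton groups are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides whether the group generated by an invertible Mealy automaton is finite, even over a three-letter alphabet. This answers a question of Grigorchuk, Nekrashevych and Sushchanskii. It is also undecidable whether the group is amenable, torsion, solvable or contracting, and whether it contains $C_2\wr\mathbb Z$. The same construction shows that the order problem for automorphisms of the one-sided full shift on three or more letters is undecidable.

## 1. Introduction

A *Mealy automaton* $\mathcal A$ over a finite alphabet $A$ has finitely many states. In a given state it reads a letter, writes a letter and moves to a new state. It is *invertible* if each state permutes the letters. The states then define automorphisms of the rooted tree $A^*$, and the group $G(\mathcal A)$ generated by all of them is an *automaton group*. The *section* $g|_v$ of an automorphism is defined by $g(vx)=g(v)\,g|_v(x)$. The group is *contracting* if one finite set contains all sufficiently deep sections of each element.

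Dantas, Oliveira and Gentil [DOG] embed iterated wreath products in automaton groups. They construct finite-state generators and then adjoin all their states. That last step gives little control over the resulting group. The most basic question about it is the **finiteness problem** [GNS, Problem 7.2(b)]: can one decide from $\mathcal A$ whether $G(\mathcal A)$ is finite?

### Previous results

Gillibert [G1] proved that finiteness is undecidable for automaton *semigroups*, using non-invertible automata. Gillibert [G2] and Bartholdi–Mitrofanov [BM] proved that it is undecidable whether a given *element* of an automaton group has finite order. This does not settle the finiteness problem, because the sections of an element of finite order can generate an infinite group.

Finiteness is decidable for invertible-reversible automata with two letters or two states (Klimann [K]), for bounded automata (Bondarenko–Wächter [BW]), and for bounded automatic actions (Bartholdi [B]). The general problem is recorded as open in [DRW].

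A *reset automaton* is one whose next state depends only on the letter read. For these, finiteness is equivalent to periodicity of a one-way cellular automaton (Silva–Steinberg [SS], Delacourt–Ollinger [DO]). Delacourt and Ollinger gave evidence that this is undecidable, and Olukoya [O] gave sufficient conditions for infiniteness. Kari and Ollinger [KO] proved periodicity undecidable for reversible cellular automata in which information may travel in both directions.

### New results

Fix an alphabet $A$ with at least three letters. "Halts" means "halts on the empty input".

**Theorem A.** There is an algorithm that, given a Turing machine $M$, constructs invertible Mealy automata $\mathcal A_0,\mathcal A_1$ over $A$ with the following properties.

1. If $M$ halts, then $G(\mathcal A_0)$ is a finite 2-group and $G(\mathcal A_1)$ contains a nonabelian free group.
2. If $M$ does not halt, then both groups are amenable, non-solvable and non-contracting, and both contain $C_2\wr\mathbb Z$.

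**Corollary B.** For automata over $A$, each of the following properties of $G(\mathcal A)$ is undecidable: being finite, torsion, nilpotent, solvable, contracting, amenable, or of subexponential growth; containing $C_2\wr\mathbb Z$; containing a nonabelian free group. Moreover, no computable function of the number of states bounds the orders of the finite groups $G(\mathcal A)$.

**Theorem C.** It is undecidable whether an automorphism of the one-sided full shift $A^{\mathbb N}$, given by its local rule, has finite order. The finiteness problem is undecidable for groups generated by invertible reset automata, with the alphabet part of the input.

Three letters is optimal in the first assertion of Theorem C, since the one-sided 2-shift has only two automorphisms [H]. We do not settle the finiteness problem restricted to two-letter automata.

### Method

We construct groups $G_n$ of one-way cellular automata, together with homomorphisms
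$$G_n\to G_{n+1}\wr \mathrm{Sym}(X_n),\qquad X_n\text{ finite},$$
whose kernels are locally finite. When $M$ halts, the tower ends in a trivial group or a free group. Adjoining states again changes the group only by a locally finite kernel.

The self-reference follows the fixed-point method of Gács and of Durand–Romashchenko–Shen (see [DRS]). The main difficulty is to make the simulation reversible and one-way, while controlling it on *all* configurations. For this we use Bennett's uncomputation [Be] and the technique of Barenco et al. [Ba] for computing with uninitialized auxiliary bits.

Apart from textbook facts, the only external result used is the amenability theorem stated in Section 6. It is not needed for the finiteness problem.

## 2. From cellular automata to automaton groups

For a finite alphabet $B$, call $\Phi:B^{\mathbb Z}\to B^{\mathbb Z}$ *one-way* if $\Phi(x)_i=\varphi(x_{i-r},\dots,x_i)$ for some radius $r$ and local rule $\varphi$. Let $\mathcal H(B)$ be the group of bijections $\Phi$ such that $\Phi$ and $\Phi^{-1}$ are one-way. After reflecting $\mathbb Z$, this is the automorphism group of the one-sided full shift.

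Let $\Phi_1,\dots,\Phi_k\in\mathcal H(B)$ have rules $\varphi_j$ of a common radius $r\ge1$. Define an automaton $\mathcal A$ with states $(j,u)$, where $u\in B^r$. On reading $a$, this state writes $\varphi_j(ua)$ and moves to $(j,u')$, where $u'$ consists of the last $r$ letters of $ua$. The next lemma extends an observation of [SS].

**Lemma 1.** The automaton $\mathcal A$ is invertible, and $G(\mathcal A)$ maps onto $\langle\Phi_1,\dots,\Phi_k\rangle$ with locally finite kernel. If every $\Phi_j$ fixes a constant configuration $\#^{\mathbb Z}$, this map has a splitting whose image consists of elements $g$ with $g|_\#=g$.

*Proof.* Suppose $x,x'$ agree at negative positions and $\Phi_j(x)_0=\Phi_j(x')_0$. Their images then agree at all positions $\le0$. Since $\Phi_j^{-1}$ is one-way, $x_0=x'_0$. Thus $\mathcal A$ is invertible.

Say that a tree automorphism $g$, acting on $B^{\mathbb N}$, *shadows* $\Phi\in\mathcal H(B)$ if there is $R$ such that
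$$g(x_0x_1\cdots)_i=\Phi(x)_i\qquad\text{for all }x\in B^{\mathbb Z},\ i\ge R.$$
By shift invariance, $g$ shadows at most one $\Phi$. Since $\Phi$ and $\Phi^{-1}$ have finite radius, shadowing is compatible with products and inverses. The state $(j,u)$ shadows $\Phi_j$, so we obtain the required surjection. An element of its kernel changes only the first $R$ letters, for some $R$. Such automorphisms form an increasing union of finite groups.

For the splitting, restrict to the invariant set of configurations equal to $\#$ at all negative positions, identified with $B^{\mathbb N}$. This homomorphism sends $\Phi_j$ to the state $(j,\#^r)$. Shift invariance gives $g|_\#=g$ on its image. ∎

We will work with binary sequences. Let $\mathcal T_w$ be the group of bijections $g$ of $\mathbb F_2^{\mathbb Z}$ that commute with translation by $w$, and for which both $g$ and $g^{-1}$ have the form
$$x_p\longmapsto x_p+\gamma_p(x_{p-r},\dots,x_{p-1})\qquad(p\in\mathbb Z)$$
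for some $r$. Let $\mathcal T_w^0$ be the stabilizer of the zero sequence. Assume $A\supseteq\{0,1,\#\}$, and call the letters other than $0,1$ *separators*. The following is a marker construction in the style of Kim and Roush [KR].

**Lemma 2.** There is an injective homomorphism $\iota:\mathcal T_w^0\to\mathcal H(A)$, computable on local rules uniformly in $w$, whose image changes only bits and keeps them bits.

*Proof.* In a configuration, call $p$ a *site of type* $j\in\{0,\dots,w-1\}$ if position $p-j-1$ holds a separator and positions $p-j,\dots,p$ hold bits. The predecessor of a site $p$ of positive type is $p-1$. A site $p$ of type $0$ has predecessor $p-2$ if that is a site of type $w-1$, and has no predecessor otherwise.

The sites split into maximal chains. Index each chain by consecutive integers congruent to the types modulo $w$. Extend its bits by zeros to a sequence in $\mathbb F_2^{\mathbb Z}$, apply $g$, and write the new values back into the chain. Leave all other positions unchanged. This defines $\iota(g)$.

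The rule is shift invariant and inspects a bounded window to the left. The chains do not change. The added zeros on the left remain zero because $g(0)=0$, and the added values on the right have no effect on the chain. Hence $\iota$ is a homomorphism. Configurations consisting of blocks of $w$ bits separated by single $\#$'s show that it is injective. ∎

**Proposition 3.** From generators of a finitely generated subgroup $H\le\mathcal T_w^0$, one can compute an invertible automaton $\mathcal A$ over $A$ such that:

1. $G(\mathcal A)\cong\Lambda\rtimes H$ with $\Lambda$ locally finite;
2. if $H$ is finite, then $G(\mathcal A)$ is a finite 2-group;
3. if $H$ has an element of infinite order, then $G(\mathcal A)$ contains $C_2\wr\mathbb Z$ and is not contracting.

*Proof.* Identify a binary sequence with the pair $(x,y)$ of its even and odd subsequences. Put $\tilde g(x,y)=(gx,y)$ for $g\in H$, and $L(x,y)=(x,y+x)$. These maps lie in $\mathcal T_{2w}^0$. The conjugates
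$$\tilde g^{-1}L\tilde g:(x,y)\mapsto(x,y+gx)$$
are commuting involutions. So the group $H^+$ generated by $L$ and the $\tilde g$ is a semidirect product of an elementary abelian 2-group with $H$. Apply Lemmas 2 and 1 to generators of $H^+$. Extensions of locally finite groups by locally finite groups are locally finite, so (1) follows.

If $H$ is finite, then $G(\mathcal A)$ is locally finite and finitely generated, hence finite. Every state permutes $A$ by a power of $(0\,1)$, so it is a 2-group.

Suppose $g\in H$ has infinite order. The conjugates of $L$ by powers of $\tilde g$ are distinct, so they span an infinite cyclic $\mathbb F_2[\tau^{\pm1}]$-module. Every proper quotient of this ring is finite, so the module is free. Thus $\langle L,\tilde g\rangle\cong C_2\wr\mathbb Z$. Finally, the splitting in Lemma 1 supplies infinitely many elements equal to their own sections at $\#^j$ for every $j$. This rules out contraction. ∎

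## 3. One-way reversible circuits

A *gate* $(p,I)$ consists of a target $p\in\mathbb Z$ and a finite set $I$ of integers smaller than $p$. It performs
$$x_p\mathrel{+}=\prod_{q\in I}x_q ,$$
where the empty product is $1$. It is an involution, and its *support* is $I\cup\{p\}$. It is *elementary* if $I\subseteq\{p-2,p-1\}$.

A *circuit* $Q$ is a finite list of gates, numbered from $0$ and applied in the listed order. Write $Q^{-1}$ for the reversed list and $Q+j$ for the translate by $j$.

If a gate is supported in an interval of $w$ integers, its translates by $w\mathbb Z$ have disjoint supports. Applying them simultaneously gives its *$w$-periodization*, an element of $\mathcal T_w$. Let $[Q]_w$ be the result of applying the periodized gates of $Q$ in order. Disjointness of supports also gives:

> $(*)$ If all of $Q$ is supported in one interval of $w$ integers, then $[Q]_w$ applies the circuits $Q+jw$, $j\in\mathbb Z$, simultaneously.

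A *description* of a circuit is an expression built from gates using concatenation, reversal and loops
$$\mathrm{loop}(Q,k,j)=Q,\ Q+j,\ \dots,\ Q+(k-1)j .$$
Integers are written in binary, and each set $I$ is written as a list of intervals.

Given a description and $t$, one can compute the circuit's length and its gate number $t$ in polynomial time. Indeed, compute the lengths of the subexpressions from the bottom up; they have polynomially many digits. Then descend through the expression, using division with remainder at loops.

**Lemma 4 (compilation).** From a description of $Q$ one can compute in polynomial time a description of a circuit $\widehat Q$ of elementary gates with these properties.

1. A gate of $Q$ supported in an interval of $k$ integers contributes at most $4k$ gates to $\widehat Q$.
2. If each gate of $Q$ is supported in an interval of $v$ integers, then $[\widehat Q]_{2v}$ fixes the even bits and acts on the odd bits as $[Q]_v$.

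*Proof.* Write $h_q=x_{2q}$ and $y_q=x_{2q+1}$. Consider a gate $(p,I)$. If $I$ is empty, use $y_p\mathrel{+}=1$. Otherwise let $a=\min I$. Let $J$ be the circuit that, for $q=a,\dots,p-1$ in order, performs
$$h_{q+1}\mathrel{+}=h_qy_q\quad(q\in I),\qquad h_{q+1}\mathrel{+}=h_q\quad(q\notin I).$$
These gates are elementary, as is $y_p\mathrel{+}=h_p$. The circuit
$$K=J,\ (y_p\mathrel{+}=h_p),\ J^{-1}$$
changes only $y_p$. It adds $h_a\prod_{q\in I}y_q+\eta$, where $\eta$ depends on neither $h_a$ nor $y_p$. Therefore
$$K,\ (h_a\mathrel{+}=1),\ K,\ (h_a\mathrel{+}=1)$$
adds exactly $\prod_{q\in I}y_q$ to $y_p$ and restores every other bit, whatever its initial value.

This circuit has $4(p-a+1)$ gates and support in $[2a,2p+1]$. Its description needs a bounded number of loops for each interval of $I$. Substitute these descriptions into that of $Q$, doubling the steps of the original loops. Then (2) follows from $(*)$. ∎

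Fix a one-tape universal Turing machine $\mathsf{Univ}$ with binary input and polynomial simulation overhead. Its head and its input start at tape square $0$. When a simulated computation returns a bit, $\mathsf{Univ}$ writes that bit in square $0$ and stays idle. For a word $y$ with $|y|\le T$, put $\mathrm{out}_T(y)=1$ if square $0$ holds the symbol $1$ after $T$ steps on input $y$. Otherwise put $\mathrm{out}_T(y)=0$.

**Lemma 5 (computation).** There is a constant $b$ with the following property. Let $z$ be an interval of $b(T+1)(2T+3)$ positions. Let each letter of $y$, where $|y|\le T$, be specified as a constant or as a bit at a position to the left of $z$. Then there are a position $o\in z$ and a circuit $V$ with $O(T^2)$ gates such that:

- all targets lie in $z$, and the only other positions used are the specified input positions;
- if $z$ is initially zero, then bit $o$ equals $\mathrm{out}_T(y)$ after $V$.

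A description of $V$ is computable in time polynomial in $|y|$, $\log T$ and the binary lengths of the positions.

*Proof.* Encode a tape square, including the machine's state if the head is there, by $b$ bits. Encode a blank square without the head by $0$. Arrange that the first bit indicates the symbol $1$, and that exchanging the symbols $0$ and $1$ changes only this bit. A step of the machine is given by a fixed local rule $\delta:(\mathbb F_2^b)^3\to\mathbb F_2^b$.

Put $W=2T+3$. Divide $z$ into blocks $Y_0,\dots,Y_{(T+1)W-1}$ of $b$ bits. Regard these as $T+1$ rows, each representing squares $-T-1,\dots,T+1$. Write the initial row with $O(|y|+1)$ gates that add constants or copy input bits. Then perform
$$Y_{q+W}\mathrel{+}=\delta(Y_{q-1},Y_q,Y_{q+1})\qquad(q=1,\dots,TW-2).$$
Expanding $\delta$ into monomials makes this a single loop with a bounded number of gates in its body.

The two outermost squares of each row are blank throughout the computation, so wrapping between rows has no effect. By induction on $q$, starting from $z=0$ produces the computation table. Take $o$ to be the first bit of square $0$ in the last row. ∎

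## 4. The self-referential construction

Let $\mu$ be a binary word encoding a pair $(M,\varepsilon)$, where $\varepsilon\in\{0,1\}$. Let $e$ be the code of a Turing machine, arbitrary for now. For $n\ge n_1+|e|+|\mu|$, where $n_1$ is an absolute constant, we define circuits of elementary gates
$$P_n^s=P_n^s(e,\mu),\qquad s\in\{0,1,2,3\},$$
to be used with period $2^n$. The circuits $P_n^2$ and $P_n^3$ are always empty. For $s=0,1$ we put $P_n^s=\widehat{Q^s}$, where $Q^s$ is defined below and has period $v=2^{n-1}$.

### 4.1. If $M$ halts within $n$ steps

For $\varepsilon=0$, take $Q^0,Q^1$ empty. For $\varepsilon=1$, consider the three maps given, for all $i$, by
$$\rho:\ y_{2i+1}\mathrel{+}=y_{2i-2},\qquad \rho':\ y_{2i+1}\mathrel{+}=y_{2i-4},\qquad \sigma:\ y_{2i}\mathrel{+}=y_{2i-1}.$$
Each is the $v$-periodization of a loop of $v/2$ gates. Let $Q^0,Q^1$ be the resulting circuits for $(\rho\sigma)^2$ and $(\rho'\sigma)^2$.

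These two elements freely generate a free group. To see this, identify finitely supported sequences on $\mathbb N$ with pairs $(f_0,f_1)\in\mathbb F_2[\tau]^2$, using their even and odd subsequences. The nontrivial elements of $\langle\rho,\rho'\rangle\cong C_2^2$ add $\tau f_0$, $\tau^2f_0$ or $(\tau+\tau^2)f_0$ to $f_1$. They send $\{\deg f_0>\deg f_1\}$ into $\{\deg f_1>\deg f_0\}$. The map $\sigma$ adds $\tau f_1$ to $f_0$ and sends the second set into the first. By ping-pong, $\langle\rho,\rho',\sigma\rangle=C_2^2*C_2$. In this free product the two commutators above are free generators of the subgroup they generate.

### 4.2. If $M$ does not halt within $n$ steps

Put
$$U=U_n=4^{n+1},\qquad T=2^{\lceil\sqrt n\rceil},\qquad \kappa=2^{n-3}.$$
Divide the bits into *cells* of length $\kappa$, so that one period contains four cells. Cell $i$ has the following fields, from left to right, followed by unused bits. Numbers are stored with the least significant bit first.

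| Field | Meaning | Number of bits |
|---|---|---|
| $a_i\in\mathbb Z/2^{n+1}$ | address | $n+1$ |
| $t_i\in\mathbb Z/U$ | time | $2n+2$ |
| $s_i\in\mathbb Z/4$ | circuit selector | $2$ |
| $z_i$ | workspace | $b(T+1)(2T+3)$ |
| $u_i$ | auxiliary bit | $1$ |
| $d_i$ | data bit | $1$ |

Let $\xi$ consist of the fields $a,t,s$ of cells $-2,-1,0$, together with $d_{-2},d_{-1}$. Let $y$ be the input instructing $\mathsf{Univ}$ to run machine $e$ on $(e,\mu,1^n,\xi)$. We encode it as a constant prefix followed by the bits of $\xi$, so $|y|=O(n)$. Let $V$ and $o$ be given by Lemma 5, with workspace $z_0$.

**Updating the data.** Let $D_1$ flip every bit of $z_{-1}$ and $z_0$, add the product of these bits to $u_0$, and flip them back. Its only effect is to add
$$\chi=\mathbf 1[z_{-1}=z_0=0]$$
to $u_0$. Put
$$D_2=V,\ (d_0\mathrel{+}=u_0\cdot\text{bit }o),\ V^{-1},\qquad D=D_1,D_2,D_1,D_2.$$
The only effect of $D_2$ is to add $u_0\omega$ to $d_0$, where $\omega$ depends only on $\xi$ and $z_0$. If $z_0=0$, then $\omega=\mathrm{out}_T(y)$. Since $(u_0+\chi)\omega+u_0\omega=\chi\omega$, the only effect of $D$, on every configuration, is
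$$d_0\mathrel{+}=\chi\cdot\mathrm{out}_T(y).\tag{1}$$

**Updating the time.** The circuit $\mathrm{Inc}$ adds to each bit of $t_0$ the product of the lower bits, working from the highest bit to the lowest. It adds $1$ to $t_0$.

**Updating the selector.** The circuit $\mathrm{Sel}$ flips all bits of $t_0$. It then increments $s_0$ in the same manner, with all bits of $t_0$ as additional factors, and flips $t_0$ back. It adds $\mathbf 1[t_0=0]$ to $s_0$.

Set
$$Q^0=\mathrm{loop}(D,4,\kappa),\ \mathrm{loop}(\mathrm{Inc},4,\kappa),\qquad Q^1=\mathrm{loop}(\mathrm{Sel},4,\kappa).$$

### 4.3. Sizes and the choice of $e$

We have $T=2^{o(n)}$, while $T$ eventually exceeds every polynomial in $n$. For a sufficiently large absolute constant $n_1$, the fields therefore fit in a cell and $|y|\le T$.

By Lemma 4, the length of $P_n^s$ is at most $24\cdot2^n$ in §4.1, and is $O(2^nT^2)$ in §4.2. Enlarging $n_1$, we obtain
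$$\text{length}(P_n^s)\le4^n.\tag{2}$$

A description of $P_n^s(e,\mu)$ is computable in time polynomial in $n$. It suffices to run $M$ for $n$ steps, write down $O(n)$ gates and a bounded number of loops, and apply Lemma 4. This procedure never runs $e$. It only copies that word into the description.

Define a Turing machine $E$ as follows. On input $(e,\mu,1^n,\xi)$ of the above form, it checks that:

- the three addresses in $\xi$ are consecutive modulo $2^{n+1}$;
- the three pairs $(t,s)$ are equal;
- for this common pair, $P_{n+1}^s(e,\mu)$ has a gate number $t$, say $(p,I)$, and $p\equiv a_0\pmod{2^{n+1}}$.

If a check fails, it returns $0$. Otherwise it returns $\prod_{q\in I}d_{q-p}$. The gate is elementary, so these data bits belong to $\xi$.

The machine $E$ is independent of $\mu$ and runs in polynomial time. **From now on, $e$ is the code of $E$.** There is a constant $n_0\ge n_1+|e|$ such that, whenever $n\ge n_0+|\mu|$, the machine $\mathsf{Univ}$ completes this computation within $T$ steps. Then $\mathrm{out}_T(y)$ in (1) is the answer of $E$.

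Put $m=n_0+|\mu|$. For $n\ge m$, define
$$F_n=[P_n^0]_{2^n},\qquad S_n=[P_n^1]_{2^n},\qquad G_n=\langle F_n,S_n\rangle\le\mathcal T_{2^n}.$$
The local rules of $F_m$ and $S_m$ are computable from $\mu$.

## 5. The wreath recursion

Until Proposition 9, assume that $n\ge m$ and that $M$ does not halt within $n$ steps. Put $X_n=\mathbb Z/U\times\mathbb Z/4$. Call $c_i=(t_i,s_i)\in X_n$ the *clock* of cell $i$. Define permutations
$$\alpha(t,s)=(t+1,s),\qquad \beta(t,s)=(t,s+\mathbf 1[t=0]).$$

Call cell $i$ *linked* if
$$a_i=a_{i-1}+1,\qquad c_i=c_{i-1},\qquad z_i=0.$$
Say that $i$ *fires* if $i-1$ and $i$ are linked and $P_{n+1}^{s_i}$ has a gate number $t_i$, say $(p,I)$, with $p\equiv a_i\pmod{2^{n+1}}$.

**Lemma 6.** The map $S_n$ applies $\beta$ to every clock. The map $F_n$ performs
$$d_i\mathrel{+}=\prod_{q\in I}d_{i+q-p}$$
simultaneously at all firing cells, and then applies $\alpha$ to every clock. Neither map changes anything else. In particular, $G_n$ preserves the set of linked cells.

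*Proof.* The circuit $D$ is supported in three consecutive cells. By Lemma 4, $(*)$ and (1), the stated data updates take place one residue class of cells modulo $4$ at a time. If $i$ fires, then $i-1$ and $i-2$ have the same clock as $i$ but different addresses, so they do not fire. No update therefore reads a bit changed by another, and the updates can be made simultaneously. The statements about clocks follow from the definitions. Links are preserved because all clocks undergo the same permutation. ∎

The inverse $F_n^{-1}$ applies $\alpha^{-1}$ to every clock and then performs the same firing rule.

We regard $G_{n+1}\wr\mathrm{Sym}(X_n)$ as the group of permutations of $X_n\times\mathbb F_2^{\mathbb Z}$ of the form $(c,d)\mapsto(g(c),g|_c(d))$, with sections $g|_c\in G_{n+1}$.

**Proposition 7.** There is a homomorphism
$$\psi_n:G_n\to G_{n+1}\wr\mathrm{Sym}(X_n)$$
with locally finite kernel. Under it, $F_n$ and $S_n$ act on $X_n$ as $\alpha$ and $\beta$, and
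$$F_n|_{(U-1,0)}=F_{n+1},\qquad F_n|_{(U-1,1)}=S_{n+1}.\tag{3}$$
All other sections of $F_n$ and $S_n$ are trivial.

*Proof.* **The homomorphism.** Call a configuration *uniform* if $a_i\equiv i$ for all $i$, all clocks equal some $c$, and every bit outside the address, clock and data fields is zero. Uniform configurations form a $G_n$-invariant set, which we identify with $X_n\times\mathbb F_2^{\mathbb Z}$.

Let $g_{(t,s)}$ be the $2^{n+1}$-periodization of gate number $t$ of $P_{n+1}^s$, or the identity if there is no such gate. Lemma 6 gives
$$F_n(c,d)=(\alpha c,g_c(d)),\qquad S_n(c,d)=(\beta c,d).$$

For $0\le t<U$, put $h_{(t,s)}=g_{(t-1,s)}\circ\dots\circ g_{(0,s)}$, so $h_{(0,s)}=1$. Change coordinates by $d=h_c(d')$.

The section of $F_n$ at $c=(t,s)$ becomes $h_{\alpha c}^{-1}g_ch_c$. This is trivial for $t<U-1$. For $t=U-1$ it is $[P_{n+1}^s]_{2^{n+1}}$, by (2). The section of $S_n$ becomes $h_{\beta c}^{-1}h_c$, which is trivial because $\beta$ moves only points with $t=0$. Restriction to uniform configurations thus defines $\psi_n$.

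**The kernel.** Let $\Lambda\le\ker\psi_n$ be generated by finitely many words of length at most $\lambda$ in $F_n^{\pm1},S_n^{\pm1}$. Its elements act trivially on $X_n$. Hence, on every configuration, they change only data bits. Fix arbitrary values of all non-data bits, and fix a cell $i$. There are two cases.

*Case 1: every cell of $[i-2\lambda-1,i]$ is linked.* The cells of $[i-2\lambda,i]$ then follow the same update rules as the corresponding cells of a suitably translated uniform configuration. Give that configuration the same data on this interval. Each step reads data at distance at most two. After $k\le\lambda$ steps, the two configurations therefore have the same data on $[i-2\lambda+2k,i]$. Every generator of $\Lambda$ fixes all uniform configurations, so it fixes $d_i$. This holds for all data, so all of $\Lambda$ fixes $d_i$.

*Case 2: some $j\in[i-2\lambda-1,i]$ is not linked.* Cells $j$ and $j+1$ never fire. Thus the evolution of $(d_j,\dots,d_i)$ is independent of all other data. We obtain a homomorphism
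$$\Lambda\to\mathrm{Sym}(\mathbb F_2^{\,k}),\qquad k=i-j+1\le2\lambda+2.$$

As $i$ and the non-data bits vary, the homomorphisms from Case 2 separate the elements of $\Lambda$. A finitely generated group has only finitely many homomorphisms to these finitely many finite groups. Hence $\Lambda$ is finite. ∎

Let $K_n$ be the kernel of the action of $G_n$ on $X_n$.

**Lemma 8.** The homomorphism $K_n\to G_{n+1}$, $g\mapsto g|_{(0,0)}$, sends $F_n^U$ to $F_{n+1}$ and maps $K_n\cap[G_n,G_n]$ onto $G_{n+1}$.

*Proof.* The elements $r_j=S_n^{-j}F_n^US_n^j$ lie in $K_n$. By (3), the images of $r_0,r_1,r_2$ are $F_{n+1},S_{n+1},1$. Both $r_0r_2^{-1}$ and $r_1r_2^{-1}$ lie in $[G_n,G_n]$. ∎

**Proposition 9.**

1. If $M$ halts and $\varepsilon=0$, then $G_m$ is finite.
2. If $M$ halts and $\varepsilon=1$, then $G_m$ contains a nonabelian free group.
3. If $M$ does not halt, then for every $n\ge m$ the element $F_n$ has infinite order and $G_n$ is not solvable.

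*Proof.* Suppose $M$ halts, and let $k\ge m$ be least such that it halts within $k$ steps.

If $\varepsilon=0$, then $G_k$ is trivial. Whenever $m\le n<k$ and $G_{n+1}$ is finite, Proposition 7 shows that $G_n$ is locally finite, hence finite. Downward induction proves (1).

If $\varepsilon=1$, then $G_k$ is free of rank two. Free subgroups lift through surjections, so Lemma 8 and downward induction prove (2).

Suppose $M$ does not halt. If $F_n^j=1$ with $j>0$, then $U_n$ divides $j$, and $F_{n+1}^{j/U_n}=1$. Repeating this gives an infinite decreasing sequence of positive integers, which is impossible. In particular, every $G_n$ is nontrivial. If $G_n$ were solvable, Lemma 8 would make $G_{n+1}$ solvable of smaller derived length, and we would again obtain an infinite descent. ∎

## 6. Amenability

We use the following theorem of Juschenko, Nekrashevych and de la Salle. It is their theorem on homeomorphisms of bounded type [JNS, §4], for Bratteli diagrams with one vertex on each level.

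> **Theorem (JNS).** Let $Y_1,Y_2,\dots$ be finite sets, and let $\Gamma$ be a group of automorphisms of the rooted tree with levels $Y_1\times\dots\times Y_k$. Suppose that, for each $g\in\Gamma$, the number of nontrivial sections of $g$ on level $k$ is bounded independently of $k$. Suppose also that the group of germs of the stabilizer of each boundary point is amenable. Then $\Gamma$ is amenable.

The sizes of the sets $Y_k$ need not be bounded.

**Proposition 10.** If $M$ does not halt, then $G_m$ is amenable.

*Proof.* We first show:

> $(**)$ If $g\in G_n$ has word length less than $U_n$ and fixes $c\in X_n$, then $g|_c=1$.

The Schreier graph on $X_n$ consists of four $\alpha$-cycles of length $U_n$, one $\beta$-cycle through the points $(0,s)$, and $\beta$-loops elsewhere. Label its edges by the sections of the generators. A word for $g$ traces a closed path at $c$, and $g|_c$ is the product of the labels along it.

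A path of length less than $U_n$ omits an edge of each $\alpha$-cycle. After these four edges are deleted, every remaining $\alpha$-edge is a bridge. Only $\alpha$-edges can have nontrivial labels, and the labels on bridges cancel along a closed path. This proves $(**)$.

Iterating Proposition 7 gives homomorphisms
$$\theta_k:G_m\to G_k\wr\mathrm{Sym}(X_m\times\dots\times X_{k-1}).$$
Their kernels increase. They are locally finite by induction, since $\ker\theta_{k+1}/\ker\theta_k$ embeds in a finite power of $\ker\psi_k$. The maps also define an action of $G_m$ on the rooted tree with successive alphabets $X_m,X_{m+1},\dots$. Let $\Gamma$ be its image.

By (3), taking sections does not increase word length. Given $g\in G_m$, choose $k$ with $U_k$ larger than its length. Applying $(**)$ to its sections in $G_k$ shows that $g$ has trivial section in $G_{k+1}$ at every vertex of $X_m\times\dots\times X_k$ that it fixes. This has two consequences.

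- If $g$ acts trivially on the tree, then $g\in\ker\theta_{k+1}$. So the kernel of $G_m\to\Gamma$ is locally finite.
- If $g$ fixes a boundary point, it fixes a neighbourhood of that point pointwise. So all groups of germs are trivial.

On each positive level, $F_m$ has at most two nontrivial sections and $S_m$ has none. Every element of $\Gamma$ therefore has boundedly many nontrivial sections per level. By the JNS theorem, $\Gamma$ is amenable. Hence so is $G_m$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Given $M$ and $\varepsilon$, construct $G_m$. It permutes the finite set of $2^m$-periodic binary sequences. The stabilizer $H$ of the zero sequence therefore has finite index, and Schreier's algorithm computes generators for it. Let $\mathcal A_\varepsilon$ be the automaton that Proposition 3 associates with $H$.

If $M$ halts, Proposition 9 shows that $H$ is finite for $\varepsilon=0$ and contains a nonabelian free group for $\varepsilon=1$. Proposition 3 gives assertion (1).

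Suppose $M$ does not halt. Then $H$ is amenable by Proposition 10, and it contains a nontrivial power of the infinite-order element $F_m$. In the zero configuration all addresses are equal, so no cell ever fires. Hence $K_m\le H$. By Lemma 8 and Proposition 9, $K_m$ maps onto the non-solvable group $G_{m+1}$, so $H$ is not solvable. Proposition 3 gives assertion (2). ∎

**Proof of Corollary B.** Each listed property distinguishes the halting case from the non-halting case. Use $\mathcal A_1$ for amenability and free subgroups, and $\mathcal A_0$ for the others.

Equality of products of states is decidable, by comparing finite transducers. A computable bound on finite orders would therefore decide finiteness: enumerate balls in the group until they stabilize or exceed the bound. ∎

**Proof of Theorem C.** Take $\varepsilon=0$, and compute $j>0$ with $F_m^j(0)=0$. By Lemma 2 and Proposition 9, the automorphism $\Phi=\iota(F_m^j)\in\mathcal H(A)$ has finite order exactly when $M$ halts.

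Let $r\ge1$ be a radius for $\Phi$. Grouping letters into blocks of length $r$ turns $\Phi$ into an element of $\mathcal H(A^r)$ of radius one and the same order. Its automaton in Lemma 1 remembers only the last letter read, so it is a reset automaton. By that lemma, its group is finite exactly when $\Phi$ has finite order. ∎

## References

- **[B]** L. Bartholdi, *Automatic actions I. Bounded automata and orbits*, arXiv:2606.08101.
- **[Ba]** A. Barenco et al., *Elementary gates for quantum computation*, Phys. Rev. A 52 (1995).
- **[Be]** C. H. Bennett, *Logical reversibility of computation*, IBM J. Res. Develop. 17 (1973).
- **[BM]** L. Bartholdi, I. Mitrofanov, *The word and order problems for self-similar and automata groups*, arXiv:1710.10109.
- **[BW]** I. Bondarenko, J. P. Wächter, *On orbits and the finiteness of bounded automaton groups*, arXiv:1912.06897.
- **[DO]** M. Delacourt, N. Ollinger, *Permutive one-way cellular automata and the finiteness problem for automaton groups*, Computability in Europe 2017.
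- **[DOG]** A. C. Dantas, J. R. Oliveira, T. Gentil, *On wreath product occurring as subgroup of automata group*, arXiv preprint, May 2024.
- **[DRS]** B. Durand, A. Romashchenko, A. Shen, *Fixed-point tile sets and their applications*, J. Comput. System Sci. 78 (2012).
- **[DRW]** D. D'Angeli, E. Rodaro, J. P. Wächter, *The finiteness problem for automaton semigroups of extended bounded activity*, arXiv:2406.20056.
- **[G1]** P. Gillibert, *The finiteness problem for automaton semigroups is undecidable*, arXiv:1304.2295.
- **[G2]** P. Gillibert, *An automaton group with undecidable order and Engel problems*, J. Algebra 497 (2018).
- **[GNS]** R. I. Grigorchuk, V. V. Nekrashevych, V. I. Sushchanskii, *Automata, dynamical systems, and groups*, Proc. Steklov Inst. Math. 231 (2000).
- **[H]** G. A. Hedlund, *Endomorphisms and automorphisms of the shift dynamical system*, Math. Systems Theory 3 (1969).
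- **[JNS]** K. Juschenko, V. Nekrashevych, M. de la Salle, *Extensions of amenable groups by recurrent groupoids*, Invent. Math. 206 (2016).
- **[K]** I. Klimann, *The finiteness of a group generated by a 2-letter invertible-reversible Mealy automaton is decidable*, STACS 2013.
- **[KO]** J. Kari, N. Ollinger, *Periodicity and immortality in reversible computing*, MFCS 2008.
- **[KR]** K. H. Kim, F. W. Roush, *On the automorphism groups of subshifts*, Pure Math. Appl. Ser. B 1 (1990).
- **[O]** F. Olukoya, *The finiteness problem for groups generated by reset automata*, Groups Geom. Dyn. 20 (2026), 1099–1145.
- **[SS]** P. V. Silva, B. Steinberg, *On a class of automata groups generalizing lamplighter groups*, Internat. J. Algebra Comput. 15 (2005).
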